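\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\pair}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{$\ell$-Class groups in almost all Kummer towers}
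\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\ell$ be an odd prime and $K_{n,m}=\Q(a^{1/\ell^n},\zeta_{\ell^m})$. We study the $\ell$-class groups of these fields for almost all positive integers $a$. For the pure field $\Q(a^{1/\ell})$ we find the exact $\ell$-rank, and prove that $\ell$ times the $\ell$-class group has the Cohen--Lenstra distribution. For the whole tower we prove that the $\ell$-ranks are bounded in $n$ for every $m$, and that the class numbers satisfy an Iwasawa formula with $\mu=0$. The results are unconditional and include irregular $\ell$. The main tools are a self-adjoint matrix attached to global duality and a cancellation theorem for its coefficients.
\end{abstract}

\section{Introduction}
Throughout, $\ell$ is an odd prime and $a$ is a positive integer. For $n,m\ge0$ put $K_{n,m}=\Q(a^{1/\ell^n},\zeta_{\ell^m})$. Write $A_{n,m}$ for the $\ell$-part of its class group and $h_{n,m}$ for its class number. Li, Ouyang, Xu and Zhang \cite{LOXZ} determined all the $A_{n,m}$ for certain prime radicands. For instance, these groups vanish if $\ell$ is regular and $a$ is a prime which is a primitive root modulo $\ell^2$. They asked what happens when $a$ has several prime factors. We treat this question for \emph{almost all} $a$, that is, for a set of natural density one.

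We begin with the pure field $K_{1,0}=\Q(a^{1/\ell})$. Let $t(a)$ be the number of primes totally ramified in it, and let $r_2=(\ell-1)/2$ be its unit rank. The following results are known.
\begin{enumerate}
\item[(i)] (\cite{RZ}) One has $\rank_\ell A_{1,0}\ge t(a)-O_\ell(1)$, so $A_{1,0}$ itself has no limiting distribution.
\item[(ii)] Gerth \cite{Ger86} studied densities for the $3$-ranks of pure cubic fields. For prime $a$, bounds and criteria for the $\ell$-rank are given in \cite{CE,SS}.
\item[(iii)] For \emph{cyclic} fields of degree $\ell$, Gerth \cite{Ger87} proposed that the Cohen--Lenstra heuristics hold once the genus part is removed. This was proved by Koymans and Pagano \cite{KP} under GRH, and by Smith \cite{Smi} unconditionally.
\item[(iv)] Koymans and Smith \cite{KS} found the distribution of the $3$-Selmer groups in cubic twist families of elliptic curves over $\Q$. As for pure fields, the first descent group is large, and they control the first Cassels--Tate pairing on it.
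\end{enumerate}
The results in (iii) concern twists by Galois characters, and do not cover the non-Galois fields $K_{1,0}$. Our first theorem gives the complete law for these fields.

\begin{thm}\label{thm:pure}
$(1)$ For almost all $a$, the group $A_{1,0}[\ell]$ is generated by the totally ramified primes, and
\[\rank_\ell A_{1,0}=t(a)-\frac{\ell+1}{2}.\]

$(2)$ For every finite abelian $\ell$-group $A$,
\[\lim_{B\to\infty}\frac{\#\{a\le B:\ \ell A_{1,0}\cong A\}}{B}=\frac{1}{|A|^{r_2}\,|\Aut A|}\prod_{i>r_2}(1-\ell^{-i}).\]
\end{thm}

The rank of $A_{1,0}$ and the group $\ell A_{1,0}$ together determine $A_{1,0}$. For example, the field $\Q(\sqrt[3]{a})$ has no ideal class of order $9$ for a set of $a$ of density $\prod_{i\ge2}(1-3^{-i})=0.840\ldots$.

Now let $n$ vary. When $\ell$ is totally ramified in the tower, Lei \cite[Corollary 3.4]{Lei} gives a growth formula of the shape $v_\ell(h_{n,m})=\mu_m\ell^n+\lambda_mn+O(1)$. The results of \cite{LOXZ} show that $\mu_m=0$ for their radicands. The theorem of Ferrero and Washington concerns the cyclotomic direction and does not give this vanishing. We prove the following, with no condition at $\ell$. Let $r(a)$ be the number of prime factors of $a$.

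\begin{thm}\label{thm:tower}
For almost all $a$ the following hold.

$(1)$ The Galois group of the maximal unramified abelian pro-$\ell$ extension of $K_{\infty,\infty}$ is finitely generated over $\Z_\ell[[\Gamma]]$, where $\Gamma=\Gal(K_{\infty,\infty}/K_{\infty,1})$.

$(2)$ For every $m\ge0$, the $\ell$-rank of $A_{n,m}$ is bounded in $n$, and there is an integer $\lambda_m\ge0$ with
\[v_\ell(h_{n,m})=\lambda_mn+O(1).\]
If $m\ge2$, the error term is constant for large $n$.

\noindent Moreover, for each $\epsilon>0$ there is a constant $C$ such that, for all $a$ outside a set of upper density at most $\epsilon$,
\[\rank_\ell A_{n,m}\le [K_{0,m}:\Q]\,(r(a)+C)\qquad\text{for all }n\ge0,\ m\ge1.\]
\end{thm}

\begin{rmk}
The proofs use that $a$ has many prime factors. They say nothing about prime radicands, and they do not decide whether $\lambda_m=0$.
\end{rmk}

Both theorems come from one mean value theorem for Selmer groups. Global reciprocity gives a self-adjoint matrix $M$, with one variable for each prime, which computes these groups for many radicands at once. It is a form of the arithmetic Alexander matrix, whose coefficients are Milnor invariants; see \cite{Mor}. We expand the size of a Selmer group in characters, as in \cite{HB,FK}, and show that every term involving a non-constant coefficient of $M$ cancels. Differencing over cubes of primes to reach a Frobenius symbol is Smith's idea \cite{Smi}. Here it is combined with the Cauchy--Schwarz inequality, which already appears in this setting in \cite{KS}, to give a saving that exceeds the number of terms. A stability argument in the style of Fukuda \cite{Fuk} and \cite{LOXZ} then passes from finitely many layers to the whole tower.

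In \S2 we fix notation and construct $M$. The cancellation estimates are in \S3 and the mean value theorem is in \S4. Theorem~\ref{thm:pure} is proved in \S5 and Theorem~\ref{thm:tower} in \S6.

\section{Preliminary}

\subsection{Notations and Conventions}
Let $K=\Q(\zeta_\ell)$. A compatible system $(\zeta_{\ell^n})$ identifies the groups $\mu_{\ell^n}$ and $\Z/\ell^n$. Let $\chi$ be the cyclotomic character and $\omega$ the Teichm\"uller character. Write $\Z_\ell^\times=\Delta\times\Gamma$, and let $\gamma=1+\ell$ generate $\Gamma$. Put
\[G=H\rtimes\Z_\ell^\times,\qquad H=\Z_\ell(1)=\pair{\tau},\qquad T=\tau-1,\qquad \Lambda=\Z_\ell[[G]].\]
The radical of $\Lambda$ is $\fm=(\ell,T,\gamma-1)$, and $T\Lambda=\Lambda T$.

Let $\cG$ be the Galois group over $\Q$ of the maximal pro-$\ell$ extension of $K$, and fix a lift of $\Delta$ to $\cG$. Each $b\in\Q^\times$ has a unique compatible system of $\ell^n$-th roots fixed by $\Delta$. This gives Kummer cocycles $\kappa_b$, additive in $b$, and a homomorphism $\rho_a:\cG\to G$, $g\mapsto\tau^{\kappa_a(g)}\chi(g)$.

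For a prime $v$, define $D_v\supset\Delta_v$ in the same way over $\Q_v$, and put $g_v=[\Delta:\Delta_v]$. We only use embeddings of algebraic closures for which $D_v\to\cG$ takes $\Delta_v$ into $\Delta$. For $q\ne\ell$, the group $D_q$ is generated by $\Delta_q$ and two elements $\tau_q,\varphi_q$. Here $\tau_q$ generates inertia and $\kappa_q(\tau_q)=1$, while $\varphi_q$ commutes with $\Delta_q$ and is the $\ell$-part of a Frobenius element.

Modules are finite $\ell$-groups unless stated otherwise. The simple ones are the $\F_\ell(j)$, $j\bmod(\ell-1)$. We write $N^{(j)}$ for the $\omega^j$-eigenspace of $\Delta$, and $N^*=\Hom(N,\mu_{\ell^\infty})$. The evaluation pairing is $\pair{\ ,\ }$, and adjoints are taken for it; thus $g^*=\chi(g)g^{-1}$. \emph{All cocycles are required to vanish on $\Delta$, or on $\Delta_v$.} Every class has such a representative, which is unique if $N$ is simple. The coboundaries are then the $\partial\eta$ with $\eta$ fixed by $\Delta$, or by $\Delta_v$.

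Fix a finite set of primes $\Sigma\ni\ell$ such that the primes above $\Sigma$ generate the class group of $K$. Fix $e\ge1$ and put $\psi(x)=\exp(2\pi ix/\ell^e)$. For a finite set of primes $\cP\supset\Sigma$ let
\[R=\bigl((\Z/\ell^e)[t_p:p\in\cP]/I^e\bigr)\rtimes(\Z/\ell^{2e})^\times,\qquad I=(t_p:p\in\cP),\]
where $c\in(\Z/\ell^{2e})^\times$ conjugates $1+t_p$ to $(1+t_p)^c$. The group $\cG$ acts on $R$-modules through $g\mapsto\prod_p(1+t_p)^{\kappa_p(g)}\chi(g)$. The same ring with the single variable $T$ is a quotient $\Lambda_e$ of $\Lambda$. If the prime factors of $a$ lie in $\cP$, then $1+t_p\mapsto(1+T)^{v_p(a)}$ makes every $\Lambda_e$-module an $R$-module, with Galois action through $\rho_a$.

For an $R$-module $N$, let $Z(N)$ be the group of cocycles on $\cG$ unramified outside $\cP$, and $Z_v(N)$ the group of cocycles on $D_v$.

\subsection{Local coordinates}
We shall use the following principle. A functor such as $Z$ or $Z_v$, on modules over a finite ring, is represented by a finite module carrying a universal cocycle. Suppose it is naturally embedded in a sum of eigenspaces of $N$ by means of some coordinates. Then the coordinates of the universal cocycle generate the representing module. Hence the image is the kernel of a matrix over the ring, and \emph{every natural map from the functor to a sum of eigenspaces is given by a matrix in the coordinates.}

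For $q\in\cP\setminus\Sigma$ put
\[X_q(N)=\{\eta\in N:\delta\eta=\omega(\delta)\eta\text{ for }\delta\in\Delta_q\},\qquad Y_q(N)=N^{\Delta_q}.\]

\begin{lem}\label{lem:coord}
There are sums $X_\Sigma(N)$, $Y_\Sigma(N)$ of $\Delta$-eigenspaces of $N$ and natural injections
\[(x_q,y_q):Z_q(N)\to X_q(N)\oplus Y_q(N),\qquad (x_\Sigma,y_\Sigma):\bigoplus_{v\in\Sigma}Z_v(N)\to X_\Sigma(N)\oplus Y_\Sigma(N),\]
bijective for simple $N$, with the following properties.

$(1)$ In each case $Y(N)$ is dual to $X(N^*)$, and the local Tate pairing is $\pair{y,x'}-\pair{x,y'}$, up to one overall sign.

$(2)$ The coordinate $x_q$ is the projection of $z(\tau_q)$ to $X_q(N)$, and it determines $z(\tau_q)$. The coordinate $y_q$ is a combination of $z(\varphi_q)$ and $z(\tau_q)$. Its coefficients depend only on $q\bmod\ell^{3e}$ and the action of $D_q$. If $\tau_q$ acts trivially and $z(\tau_q)=0$, then
\begin{equation}\label{eq:y}
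y_q=\tfrac12(1+\varphi_q^{-1})z(\varphi_q).
\end{equation}
A pair $(0,y)$ is a cocycle if $\tau_qy=y$. If $\tau_q$ acts trivially, $(x,y)$ is a cocycle if $\varphi_qx=\chi(\varphi_q)x$.

$(3)$ The coordinates at $\Sigma$ depend only on the actions of $\Delta$ and of the $D_v$, $v\in\Sigma$. The number of eigenspaces in $Y_\Sigma$ is $r_2+\sum_{v\in\Sigma}g_v$.

$(4)$ Let $X=X_\Sigma\oplus\bigoplus_qX_q$ and $Y=Y_\Sigma\oplus\bigoplus_qY_q$. Then $x:Z(N)\to X(N)$ is injective, and it is bijective for simple $N$.
\end{lem}

\begin{proof}
Let $q\notin\Sigma$, and omit $q$ from the notation. A cocycle on $\pair{\tau}\rtimes\Delta_q$ is determined by $x$, and every $x$ occurs, as one checks on simple modules. Let $\Phi$ be the Frobenius element with $\ell$-part $\varphi$ and prime-to-$\ell$ part in $\Delta_q$. The invariant of a class in $H^2(D_q,\mu_{\ell^e})$ measures the failure of the relation $\Phi\tau\Phi^{-1}=\tau^q$ in the corresponding extension. Thus, up to a universal sign, the invariant of $z\cup z'$ is
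\[q^{-1}\Bigl(\pair{z(\Phi),\Phi z'(\tau)}-\pair{z(\tau^q),\tau^qz'(\Phi)}-\sum_{j=1}^{q-1}\pair{z(\tau^j),\tau^jz'(\tau)}\Bigr).\]
Regard this as a bilinear form in $(x,z(\varphi))$ and $(x',z'(\varphi))$. Replacing it by its antisymmetric part does not change it on cocycles. Every term contains $x$ or $x'$, so the result has the shape $\pair{y,x'}-\pair{x,y'}$. This defines $y$ and gives \eqref{eq:y}. The coefficient of $z(\varphi)$ in $y$ is $1$ on simple modules, hence invertible. The rest of (2) follows from the relation between $\varphi$ and $\tau$, and from naturality applied to $N^\tau\subset N$.

For $v\in\Sigma$, take generators of the pro-$\ell$ part of $D_v$ which form a $\Delta_v$-eigenbasis of its Frattini quotient. Evaluation at these generators embeds $\bigoplus_vZ_v(N)$ in $\bigoplus_jN^{(j)}\otimes W_j$, where $W_j$ is a free $\Z_\ell$-module lifting $\bigoplus_vH^1(\Q_v,\F_\ell(j))$. By the Euler characteristic formula, $\sum_j\rank W_j=2r_2+2\sum_vg_v$.

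Apply the principle above to a finite quotient of each $\Z_\ell[D_v]$. It extends the Tate pairing to a natural pairing $J$ on the larger space, which we may take antisymmetric. Choose an antisymmetric $J_0$, given by pairings $W_j\times W_{1-j}\to\Z_\ell$, which agrees with $J$ on simple modules. Then $J=J_0((1+\nu)\,\cdot\,,\,\cdot\,)$, with $\nu$ nilpotent and self-adjoint for $J_0$. The change of coordinates $(1+\nu)^{1/2}$ turns $J$ into $J_0$.

By the choice of $\Sigma$, a class with values in $\F_\ell(j)$ which is trivial at $\Sigma$ and unramified elsewhere is zero. So the classes unramified outside $\Sigma$ inject into $W_j/\ell$. By Poitou--Tate duality, the images for $j$ and $1-j$ are exact annihilators. Note that $j\ne1-j$. For one $j$ in each pair, lift the image to a summand $X_j$ and choose a complement $Y_j$. Let $X_{1-j},Y_{1-j}$ be their annihilators. This defines $X_\Sigma,Y_\Sigma$ and proves (1) and (3). The same vanishing and Poitou--Tate duality show that ramification outside $\Sigma$ can be prescribed freely. This gives (4) for simple $N$, and injectivity follows by induction on the length.
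\end{proof}

\subsection{A self-adjoint matrix}
\begin{prop}\label{prop:M}
There is a self-adjoint matrix $M:X\to Y$ over $R$ such that $y(z)=Mx(z)$ for all $N$ and all $z\in Z(N)$. Let $q_0\in\cP\setminus\Sigma$ be inert in $K$. Then $x\in X(N)$ comes from $Z(N)$ as soon as $(x,Mx)$ is a local cocycle at all primes of $\cP$ other than $q_0$.
\end{prop}

\begin{proof}
The principle gives a matrix $M$ with $y=Mx$ on $Z$, and a matrix $d$ with $x(Z)=\ker d$. Put $P=M-M^*$. Global reciprocity says that $Px(z)$ annihilates $x(Z(N^*))$, so it lies in the image of $d^*$. Applying this to the universal cocycle, we find a matrix $f$ such that $f_1=P-d^*f$ vanishes on $x(Z)$. So does $f_2=f^*d$, and $P=f_1+f_2^*$. Since $P^*=-P$, the matrix $M-\frac12(f_1-f_2)$ is self-adjoint, and we take it as $M$.

For the last statement we use induction on $N$. Let $N'\subset N$ be simple. The image of $x$ comes from a cocycle in $Z(N/N')$, which lifts locally at all primes other than $q_0$. The group $H^2(\Q_{q_0},N')$ is nonzero only for $N'=\mu_\ell$, where the local invariants sum to zero. So the obstruction to a global lift is locally trivial everywhere. It vanishes, by Poitou--Tate duality and the choice of $\Sigma$. Finally we adjust the lift by $Z(N')=X(N')$.
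\end{proof}

We index the rows and columns of $M$ by the primes $q\notin\Sigma$ and by the coordinates at $\Sigma$. We expand $M_{\alpha\beta}=\sum_\ft\ft\,M_{\alpha\beta}[\ft]$ over monomials $\ft$ in the $t_p$, with $M_{\alpha\beta}[\ft]\in(\Z/\ell^e)[(\Z/\ell^{2e})^\times]$.

\subsection{Boxes of radicands}
Fix an integer $a_\Sigma$ composed of primes in $\Sigma$. Consider the integers
\[a=a_\Sigma q_1\cdots q_r\le B,\qquad q_1<\dots<q_r\text{ primes outside }\Sigma.\]
When $\Sigma$ is large, finitely many $a_\Sigma$ account for all but an arbitrarily small proportion of the integers. So it suffices to study these families. Put $S=\Sigma\cup\{q_1,\dots,q_r\}$, $L=\log\log B$ and $h=\lfloor L^{8/9}\rfloor$. Asymptotic notation refers to $B\to\infty$, with $\Sigma$, $a_\Sigma$, $e$ and all modules fixed.

By the Tur\'an--Kubilius inequality, almost all $a$ have the following property. For every reduced class modulo $\ell^{3e}$ and every $y\le L$, the number of $q_i$ in that class with $\log\log q_i\le y$ is $y/\phi(\ell^{3e})+O(L^{7/8})$. In particular $\log\log q_i=i+O(L^{7/8})$, and
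\begin{equation}\label{eq:gap}
\log q_c\ge \exp(h/2)\log q_i\qquad(c\ge i+h).
\end{equation}
Cut $[1,\infty)$ into intervals with endpoints the powers of $1+L^{-2}$. For almost all $a$, the primes $q_h,\dots,q_r$ lie in distinct intervals and $a\le B(1+L^{-2})^{-r}$. The \emph{box} of such an $a$ is obtained by fixing $q_1,\dots,q_h$ and letting each other $q_i$ vary in its interval and its class modulo $\ell^{3e}$. The boxes are disjoint and cover almost all of our family. We work in one box, with estimates uniform in the box, and write $\E$ for the mean over it. We take for $\cP$ the union of all the sets $S$ in the box.

We call $1,\dots,r$ the \emph{positions}, and write $X_i,\Delta_i,\varphi_i,\dots$ for the objects at $q_i$. A position $i$ is \emph{split} if $q_i\equiv1\bmod\ell^{3e}$, and \emph{primitive} if $q_i$ is a primitive root modulo $\ell^2$. Fix a primitive position $i_0\le h$, called the \emph{base}. Put
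\[n_j=\#\{i\ne i_0:q_i^j\equiv1\bmod\ell\}=\frac{\gcd(j,\ell-1)}{\ell-1}L+o(L).\]

We need the following form of Chebotarev's theorem. Let $F/\Q$ be Galois of bounded degree, and an $\ell$-extension of $K$. Suppose it is unramified outside $\Sigma$ and $O(h)$ primes from positions at most $c-h$, where $c>2h$. Then \emph{the Frobenius class of $q_c$ in $F$ is equidistributed, subject to its congruence condition, with error $O(\exp(-L^4))$.} Indeed, by \cite[Theorem 1.1]{TZ} the relative error for primes up to $x$ is
\[O\bigl(\exp(-c_1\log x/\log d_F)+\exp(-c_1\sqrt{\log x})\bigr)\]
apart from the term of an exceptional zero. By \cite{Sta}, a real zero within $1/(4\log d_F)$ of $1$ comes from a quadratic subfield, and the only one here lies in $K$. The claim then follows from \eqref{eq:gap}.

\section{Cancellation over cubes of primes}

\subsection{The coefficients of $M$}
\begin{prop}\label{prop:cube}
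The embeddings at the primes of $\cP$ can be chosen so that the following holds. Let $0\le k<e$. Let $J=\{m_1,\dots,m_k,i,c\}$ be distinct positions beyond $h$, with $m_1,\dots,m_k,i\le c-h$. Let $\Lambda\eta$ be a cyclic $\Lambda_e/T$-module in which $q_i\in\Z_\ell^\times$ acts on $\eta$ as multiplication by $q_i$. Let $\theta:\Lambda\eta\to\Z/\ell^e$ be a homomorphism which is nonzero on the $\omega^{-k}$-eigenspace of $\Delta_c$. For $j\in J$, let $f_j$ be a function on the box, bounded by $1$ and independent of $q_j$. Then
\[\E\ \psi\Bigl(\theta\bigl(M_{q_cq_i}[t_{q_{m_1}}\cdots t_{q_{m_k}}]\,\eta\bigr)\Bigr)\prod_{j\in J}f_j\ll\exp(-L^3).\]
\end{prop}

\begin{proof}
Fix the primes outside $J$. Sort the choices of $(q_i,q_{m_1},\dots,q_{m_k})$ into $O(1)$ \emph{types} according to the following values:
\begin{itemize}
\item the $\kappa_{q_{m_j}}(\varphi_i)$ modulo $\ell^e$;
\item the $M_{\alpha q_i}[\ft]$, where $\alpha$ is a coordinate at $\Sigma$ or some $q_{m_j}$, and $\ft$ is a squarefree monomial in the $t_{q_{m_j}}$.
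\end{itemize}
Treat one type at a time, and absorb its indicator into $f_c$. Apply Cauchy--Schwarz in the $k+1$ variables other than $q_c$. This replaces $q_i$ by a pair $p,p'$ and $q_{m_j}$ by a pair $p_j,p_j'$. It removes all the $f_j$ except $f_c$, which does not depend on $q_c$. So the $2^{k+1}$-th power of our mean is bounded by the average over cubes of
\begin{equation}\label{eq:cube}
\Bigl|\E_{q_c}\psi\Bigl(\theta\Bigl(\sum_{\text{corners}}\pm M_{q_cq_i}[t_{q_{m_1}}\cdots t_{q_{m_k}}]\,\eta\Bigr)\Bigr)\Bigr|,
\end{equation}
where a cube counts only if all its corners have the same type. Cubes with a repeated prime are negligible.

Put $N=\Lambda\eta\otimes\Z[\varepsilon_1,\dots,\varepsilon_k]/(\varepsilon_1^2,\dots,\varepsilon_k^2)$, with $\Z_\ell^\times$ acting on each $\varepsilon_j$ by $\chi$. Let $t_{p_j}$ act as $\varepsilon_j$, let $t_{p'_j}$ act as $-\varepsilon_j$, and let the other variables act as $0$. Let $x\in X(N)$ have coordinates $\eta$ at $p$, $-\eta$ at $p'$, and $0$ elsewhere. The coefficients of $Mx$ are alternating sums over faces of the cube.

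Since the type is constant on the cube, $(Mx)_\Sigma=0$, and $\varepsilon_j$ kills the coordinates of $Mx$ at $p_j$ and $p_j'$. For the same reason $\varphi_p\eta=\chi(\varphi_p)\eta$, and likewise at $p'$. At all other primes inertia acts trivially and $x$ vanishes. By Lemma~\ref{lem:coord}(2), $(x,Mx)$ is a local cocycle everywhere. So $x=x(z)$ for a cocycle $z$, unramified outside $\Sigma$ and the primes of the cube.

Let $\tilde\theta$ be $\theta$ applied to the coefficient of $\varepsilon_1\cdots\varepsilon_k$. By \eqref{eq:y}, the phase in \eqref{eq:cube} is
\[\tilde\theta\bigl(\tfrac12(1+\varphi_c^{-1})z(\varphi_c)\bigr).\]
This no longer involves $M$. The existence and the value of $z$ do not depend on the embedding at $q_c$.

Now choose the embeddings at random, conjugating the one at each $q$ by an independent Haar random element of the centralizer of $\Delta_q$ in $\cG$. Let $F$ be the field cut out by $N$, $z$ and $\mu_{\ell^{3e}}$. By Chebotarev's theorem, $\varphi_c$ is equidistributed among the elements of $\Gal(F/K)$ which commute with $\Delta_c$ and have the prescribed action on $\mu_{\ell^{3e}}$.

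Let $P\subset\Gal(F/K)$ be the subgroup acting trivially on $N$ and $\mu_{\ell^{3e}}$. Then $z|_P$ is an equivariant homomorphism. Its image is a submodule containing $z(\tau_p)=\eta$, so it is $N$. As $|\Delta_c|$ is prime to $\ell$, the centralizer $P'$ of $\Delta_c$ in $P$ maps onto $N^{\Delta_c}$. For $g\in P'$ we have $z(g\varphi_c)=z(g)+z(\varphi_c)$. Also $\frac12(1+\varphi_c^{-1})$ is an automorphism of $N^{\Delta_c}$, and $\tilde\theta$ is nonzero on $N^{\Delta_c}$. Hence $\psi$ of the phase has mean zero on each coset of $P'$.

The choices at different primes $q_c$ are independent. So \eqref{eq:cube} has expected value $O(\exp(-L^4))$ for every cube for which $z$ exists. There are $L^{O(1)}$ choices of $J$, $\Lambda\eta$ and $\theta$, and by Markov's inequality one choice of embeddings serves for all of them.
\end{proof}

We fix such embeddings and the matrix $M$. They depend only on the box and on $e$. From now on $X$, $Y$ and $M$ are restricted to $S$.

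\subsection{Generic radicands}
The \emph{first-order data} of $a$ are the entries of $M$ modulo $I$, and the restrictions $\kappa_p|_{D_v}$ modulo $\ell^{2e}$ for $p,v\in S$. These are $O(L^2)$ quantities. Each takes $O(1)$ values and depends on at most two of the $q_i$.

Put $\varphi_i'=\tau_i^{-\kappa_a(\varphi_i)}\varphi_i$, so that $\rho_a(\varphi'_i)\in\Gamma$. A cocycle is \emph{good at $i$} if it vanishes on $\varphi_i'$. Let $\mathcal H_j$ be the group of classes with values in $\F_\ell(j)$ unramified outside $S$. We identify it with $X(\F_\ell(j))$. The class $\kappa_a\in\mathcal H_1$ is good everywhere. Let $\kappa_0\in\mathcal H_0$ be a nonzero character of $\Gamma$. It is good at $i$ exactly when $q_i^{\ell-1}\equiv1\bmod\ell^2$.

We call $a$ \emph{generic} if the following hold for all $j$.
\begin{enumerate}
\item[(G1)] A class in $\mathcal H_j$ which is ramified at no more than $L^{9/10}$ positions, and good at all split positions, is zero or a multiple of $\kappa_0$.
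\item[(G2)] The number of classes in $\mathcal H_j$, other than multiples of $\kappa_a$, which are good at all positions beyond $2h$ is at most $\ell^{\,n_{j-1}-n_j+L^{9/10}}$.
\item[(G3)] For $j=1$, each class counted in (G2) is ramified at some $q_i$ with $q_i^{\ell-1}\not\equiv1\bmod\ell^2$.
\end{enumerate}
These conditions depend only on the first-order data.

\begin{prop}\label{prop:generic}
A proportion $1-o(1)$ of the box is generic.
\end{prop}

\begin{proof}
First consider the classes whose coordinates $x_i$, $i>h$, all vanish, or are all equal if $j=1$. Modulo $\kappa_a$ they are unramified outside $\Sigma\cup\{q_1,\dots,q_h\}$, so they lie in a fixed group of order $\ell^{O(h)}$. Apart from the multiples of $\kappa_0$, a nonzero element of this group is nontrivial over $\Q(\mu_{\ell^{3e}})$. By Chebotarev's theorem it is good at each split position beyond $2h$ with probability $1/\ell+o(1)$, and these events are independent. So with probability $1-o(1)$ none of these classes violates (G1), or is counted in (G2).

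Now fix any other vector $x\in X(\F_\ell(j))$. Let $\Omega$ be a set of positions $c>2h$ with $q_c^j\equiv1\bmod\ell$. We claim that the corresponding class $z$ satisfies
\begin{equation}\label{eq:first}
\Pr(z\text{ is good at all }c\in\Omega)\le\ell^{-|\Omega|+O(h)}.
\end{equation}
Expand the indicator in characters $w\in\F_\ell^\Omega$. The phase is $\sum_cw_c(z(\varphi_c)-\kappa_a(\varphi_c)x_c)$, which is a sum of functions of at most two primes.

Let $M_{ci}^{(j)}$ be the scalar by which $M_{q_cq_i}$ acts on $\F_\ell(j)$. Self-adjointness gives $M^{(j)}_{ic}=M^{(1-j)}_{ci}$. If $q_c\equiv1\bmod\ell$, then $\kappa_{q_i}(\varphi_c)$ is $M^{(1)}_{ci}$ plus a term involving $x_\Sigma(\kappa_{q_i})$. Take $h<i\le c-h$, and split the mean into $O(1)$ parts by fixing $x_\Sigma(\kappa_{q_i})$ and $x_\Sigma(\kappa_{q_c})$. The part of the phase which depends on both $q_i$ and $q_c$ is then
\[w_cx_iM^{(j)}_{ci}+w_ix_cM^{(1-j)}_{ci}-w_cx_cM^{(1)}_{ci}-w_ix_iM^{(0)}_{ci}.\]
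Here $x_i=0$ unless $q_i^{j-1}\equiv1\bmod\ell$, and $w_i=0$ outside $\Omega$. So each $M^{(j')}_{ci}$ which occurs has $q_i^{j'-1}\equiv q_c^{j'}\equiv1\bmod\ell$. Apply Proposition~\ref{prop:cube} with $k=0$ to the sum of these $\F_\ell(j')$. The mean is negligible unless the coefficient of every $M^{(j')}_{ci}$ vanishes.

If that happens for all pairs, then for all $i,c>h$ with $|i-c|\ge h$ we have
\[w_cx_i=0\ \ (j\ne0,1),\qquad w_c(x_i-x_c)=0\ \ (j=1),\qquad (w_c-w_i)x_i=0\ \ (j=0).\]
By our assumption on $x$, this leaves only $\ell^{O(h)}$ vectors $w$. This proves \eqref{eq:first}.

There are $\ell^{o(L)}$ vectors $x$ as in (G1), and $\gg L$ split positions. There are $\ell^{n_{j-1}+O(1)}$ vectors in all. Of these, $\ell^{L/\ell+o(L)}$ have the support excluded in (G3), while $n_1=L/(\ell-1)+o(L)$. So (G1)--(G3) follow from \eqref{eq:first} and Markov's inequality.
\end{proof}

\section{Mean values of Selmer groups}

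\subsection{The Selmer groups}
Let $N$ be a $\Lambda_e$-module and $V=TN$. Assume
\begin{equation}\label{eq:hyp}
(\gamma-1)\eta\in T^2\Lambda\eta\quad(\eta\in N),\qquad\qquad \ell\eta\in T\Lambda\eta\quad(\eta\in V).
\end{equation}
For every submodule $V'\subset V$, the \emph{top} $\overline{V'}=V'/TV'$ and the \emph{socle} $V'^H$ are then semisimple. Also $\fm V^*=TV^*$.

At a position $i$ we impose the local condition $\cC_i=\partial(N^{\Delta_i})\subset Z_i(V)$. By \eqref{eq:hyp}, $\partial\eta$ takes values in $\Lambda T\eta$, and $\partial\eta(\varphi_i')\in T^2\Lambda\eta$. Hence $\cC_i$ is the graph of a map $\mathcal D_i:X_i(V)\to Y_i(V)$. This map preserves every submodule $V'$, and on $\overline{V'}$ its graph is the group of good cocycles. For $v\in\Sigma$, let $\cC_v\subset Z_v(V)$ be a subgroup which contains the coboundaries and depends only on $\rho_a|_{D_v}$ modulo $\ell^{2e}$.

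Let $\cC=\cC_\Sigma\times\prod_i\cC_i$, and let $\cC(V')$ be its subgroup with values in $V'$. A superscript $0$ means that the base coordinate is omitted or set to zero. Define
\[\cS=\{z\in Z(V):\ z\text{ is unramified outside }S,\ z(\tau_{i_0})=0,\ z|_{D_v}\in\cC_v\text{ for }v\in S\setminus\{q_{i_0}\}\}.\]
By Proposition~\ref{prop:M}, $\cS$ is the group of $\xi=(x,y)\in\cC^0$ with $Mx=y$ in $Y^0(V)$.

Give $E=V\oplus V^*$ the symmetric pairing $((x,w),(x',w'))=\pair{x,w'}+\pair{x',w}$, and do the same for each $V'$. Suppose the coordinates of $x\in X^0(V')$ generate $V'$. Let $W_x$ be the group of $w\in X^0(V'^*)$ such that the module $U$ generated by the pairs $(x_\alpha,w_\alpha)$ satisfies $(TU,U)=0$. Put
\[\cM(V')=\sum_{\xi}\frac{|W_x|}{|Y^0(V')|},\]
summed over the $\xi\in\cC^0(V')$ such that $x$ generates $V'$ and $Mx-y$ annihilates $W_x$.

\begin{thm}\label{thm:mean}
We have $\E\,\mathbf 1_{\mathrm{generic}}\bigl(|\cS|-\sum_{V'\subset V}\cM(V')\bigr)=o(1)$.
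\end{thm}

\begin{proof}
Extend $\mathcal D_i$ to $V^*$ by its adjoint, whose graph is the annihilator of $\cC_i$. For $\xi\in\cC$ and $w\in X(V^*)$, put $u=(x,w)\in X(E)$ and
\[\Psi=\pair{Mx-y,w}=\tfrac12(Mu,u)-\tfrac12\sum_i(\mathcal D_iu_i,u_i)-\pair{y_\Sigma,w_\Sigma}.\]
Then $|\cS|=|Y^0(V)|^{-1}\sum\psi(\Psi)$, summed over the $(\xi,w)$ with $u_{i_0}=0$. There are $\exp(O(L))$ terms. Let $U$ be the module generated by the coordinates of $u$. The terms with $(TU,U)=0$ give $\sum_{V'}\cM(V')$, and we must bound the others. We first record three facts.
\begin{enumerate}
\item[(a)] The graph of $\mathcal D_i$ on $E$ contains all coboundaries. Indeed $\cC_i$ contains those of $V$ and consists of cocycles.
\item[(b)] At a split position, $\mathcal D_i$ is multiplication by an element of $\Lambda_e$, and its graph is the group of good cocycles. Indeed, in any $\Lambda_e$-module the good cocycles form a natural graph over $X_i$, and they are inflated from the quotient $\Z/\ell^{2e}$ of $D_{q_i}$. Their cup products die on the larger quotient $\Z/\ell^{3e}$. So the graphs for $V$ and $V^*$ annihilate each other.
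\item[(c)] $\Psi$ is unchanged when the coordinates of a global coboundary are added to $\xi$ or to $w$. This follows from $My=$ being compatible with cocycles, that is $y(\partial\eta)=Mx(\partial\eta)$, together with self-adjointness and Lemma~\ref{lem:coord}(1).
\end{enumerate}

Fix generic first-order data; there are $\exp(O(L^2))$ choices. This fixes $\cC$. Let $k\ge1$ be maximal with $(T^kU,U)\ne0$. Let $\overline U$ be the quotient of $U$ by the annihilator of $T^kU$. It is a nonzero module killed by $T$, and $(\eta,\eta')_k=(T^k\eta,\eta')$ is a perfect pairing on it. Let $\bar u$ be the image of $u$ in $X(\overline U)$.

\smallskip
\noindent\textbf{Step 1}: We may restrict the sum to the terms which satisfy the following conditions.
\begin{enumerate}
\item[($\alpha$)] For each $i$, the element $q_i\in\Z_\ell^\times$ acts on $\bar u_i$ as multiplication by $q_i$.
\item[($\beta$)] For each split $c$, $(M\bar u)_c=\mathcal D_c\bar u_c$.
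\item[($\gamma$)] For each surjection $\pi:\overline U\to\F_\ell(0)$, $(M\pi\bar u)_{i_0}=0$.
\end{enumerate}
These depend only on $U$, $\bar u$ and the first-order data. Group the terms by $(U,\bar u)$. If a condition fails, we give a shift which permutes the group and adds a fixed nonzero constant to $\Psi$. The group then sums to zero. Each shift lies in $\fm U$ and has zero image in $\overline U$, so it preserves $U$ and $\bar u$.

For ($\alpha$), let $i\ne i_0$ and add $x_i(\partial\eta)\in T^{k+1}U$ to $u_i$, where $\eta\in(T^kU)^{\Delta_i}$. By (a), $\Psi$ changes by $-(y_i(\partial\eta),u_i)$. By \eqref{eq:y},
\[y_i(\partial\eta)\equiv\tfrac12(1+\varphi_i^{-1})(\varphi_i-1)\eta\pmod{T^{k+1}U}.\]
So the change is zero for all $\eta$ only if $\varphi_i\bar u_i=\chi(\varphi_i)\bar u_i$. This is ($\alpha$), since $\Delta_i$ acts on $u_i$ by $\omega$.

For ($\beta$), add $\eta\in T^kU$ to $u_c$. As $(T^kU,T^kU)=0$, fact (b) shows that $\Psi$ changes by $((Mu)_c-\mathcal D_cu_c,\eta)$.

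For ($\gamma$), write $\pi=(\eta_1,\,\cdot\,)$ with $\eta_1\in(T^kU)^{(1)}$. Then $\eta_1=x_{i_0}(\partial\eta)$ for some $\eta\in(T^{k-1}U)^\Delta$. The image of $\eta$ in $\overline U$ is killed by $\fm$; it is zero if $k\ge2$. So $\partial\eta$ takes values in $\fm U$ and has zero image in $\overline U$. Add $\partial\eta$ at all primes, and then subtract $\eta_1$ at the base. By (c), $\Psi$ changes by
\[-\pi((Mu)_{i_0})+\tfrac12\bigl((M_{i_0i_0}-\mathcal D_{i_0})\eta_1,\eta_1\bigr).\]
The second term is zero, because $M_{i_0i_0}\eta_1$ and $\mathcal D_{i_0}\eta_1=y_{i_0}(\partial\eta)$ lie in $\fm U$.

\smallskip
\noindent\textbf{Step 2}: We choose the positions to be varied. By the pigeonhole principle, there are primitive positions $m_1,\dots,m_k\in(h,2h]$ at which $\bar u$ has a common value $\bar\eta$. By ($\alpha$), $\Z_\ell^\times$ acts on $\bar\eta$ by $\chi$. Call $\bar u_i-\bar\eta$ the \emph{colour} of $i$. A colour is \emph{frequent} if it occurs at more than $4h$ positions.

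We claim that the frequent colours generate $\overline U$. Otherwise some surjection $\pi:\overline U\to\F_\ell(j)$ kills them all. Note that $\pi(\bar\eta)=0$ unless $j=1$. The class $z=\pi\bar u-\pi(\bar\eta)\kappa_a$ is ramified at $O(h)$ positions. By ($\beta$) it is good at all split positions. By (G1) it is zero or a multiple of $\kappa_0$. In the second case ($\gamma$) gives $z(\varphi_{i_0})=0$, so again $z=0$. The base coordinate now shows that $\pi(\bar\eta)=0$. Hence $\pi\bar u=0$, which is impossible since $u$ generates $U$.

Since $(\ ,\ )_k$ is perfect, there are positions $i>2h$ and $c\ge i+h$ with
\begin{equation}\label{eq:ends}
\bigl(\Lambda(\bar u_i-\bar\eta),\,\bar u_c-\bar\eta\bigr)_k\ne0.
\end{equation}
Put $J=\{m_1,\dots,m_k,i,c\}$.

\smallskip
\noindent\textbf{Step 3}: We isolate one coefficient of $M$. There is a cocycle $z_0$ on $H\rtimes\Delta$, with values in $\Lambda u_{m_1}$, such that $z_0(\tau)$ projects to $u_{m_1}\in E^{(1)}$. To extend it to $G$ we must solve
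\[(1-\tau^{1+\ell})z_0(\gamma)=(1+\tau+\dots+\tau^\ell-\gamma)z_0(\tau)\]
and average over $\Delta$. This is possible in $E$, since $\fm E=TE$. The right side has zero image in $\overline U$. So $U'=U+\Lambda z_0(\gamma)$ has the property that $TU'$ lies in the kernel of $U\to\overline U$. Therefore
\begin{equation}\label{eq:deg}
(T^{k+1}U',U)=0,\qquad(T^{k+2}U',U')=0.
\end{equation}

The coordinates $(u^0,y^0)$ of the global cocycle $z_0\circ\rho_a$ are determined by the first-order data, and $Mu^0=y^0$. Put $u'=u-u^0$. By self-adjointness,
\[\Psi=\tfrac12(Mu',u')+\text{a quantity determined by the first-order data}.\]
The coordinates of $u'$ at $\Sigma$ lie in $U'$. At a position, the coordinate of $u'$ lies in $U$ and its image in $\overline U$ is the colour.

Expand $(Mu',u')$ into terms $(\ft M_{\alpha\beta}[\ft]u'_\beta,u'_\alpha)$. Such a term depends only on $\alpha$, $\beta$ and the primes in $\ft$. By \eqref{eq:deg} it vanishes if $\deg\ft>k$, except that $\deg\ft=k+1$ is allowed when $\alpha$ and $\beta$ both belong to $\Sigma$. So a term can depend on all $k+2$ primes of $J$ only if $\alpha\ne\beta$ lie in $J$ and $\ft$ is the product of the other $k$ variables. It then depends only on the colours of $\alpha$ and $\beta$, and the $m_j$ have colour zero. Thus, up to terms which each omit a prime of $J$, the phase $\Psi$ equals
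\[\bigl(M_{q_cq_i}[t_{q_{m_1}}\cdots t_{q_{m_k}}](\bar u_i-\bar\eta),\ \bar u_c-\bar\eta\bigr)_k.\]

As $|J|\ge3$, the indicator of the first-order data is also a product of functions which each omit a prime of $J$. Apply Proposition~\ref{prop:cube} with $\eta=\bar u_i-\bar\eta$ and $\theta=(\,\cdot\,,\bar u_c-\bar\eta)_k$. Its hypothesis on $\eta$ follows from ($\alpha$). The map $\theta$ factors through the $\omega^{-k}$-eigenspace of $\Delta_c$, and it is nonzero by \eqref{eq:ends}. So each remaining term has mean $O(\exp(-L^3))$. Summing over all terms and all first-order data proves the theorem.
\end{proof}

\subsection{The main terms}
Suppose $V'$ has top $\bigoplus_s\F_\ell(j_s)$ and socle $\bigoplus_s\F_\ell(j'_s)$. Put
\[\vartheta(V')=\sum_sn_{j_s-1}-\sum_sn_{j'_s}.\]
The map $\eta\mapsto x_i(\partial\eta)$ from $Y_i(V')$ to $X_i(V')$ has kernel $Y_i(V'^H)$ and cokernel $X_i(\overline{V'})$. Hence
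\begin{equation}\label{eq:euler}
\frac{|\cC^0(V')|}{|Y^0(V')|}=\ell^{\vartheta(V')}\frac{|\cC_\Sigma(V')|}{|Y_\Sigma(V')|}.
\end{equation}

\begin{prop}\label{prop:main}
Let $a$ be generic.

$(1)$ We have $\cM(V')\le\ell^{\vartheta(V')+o(L)}$.

$(2)$ Suppose all $j_s=1$. Then the map $\cC^0(V')\to Y^0(\overline{V'})$, $\xi\mapsto M\bar x-\bar y$, is surjective, even on the subgroup $\xi_\Sigma=0$. Moreover
\[\cM(V')\le|\Hom_G(V',(TV')^*)|\ \ell^{\vartheta(V')}\frac{|\cC_\Sigma(V')|}{|Y_\Sigma(V')|}.\]
\end{prop}

\begin{proof}
The group $W_x$ contains $X^0(\overline{V'}{}^*)$, so only those $\xi$ with $M\bar x=\bar y$ contribute. If $w\in W_x$, then $U\cap V'^*$ annihilates $TV'$. So $U$ defines a $G$-homomorphism $\beta:V'\to(TV')^*$, and $w$ reduces to $\beta x$. Hence
\begin{equation}\label{eq:W}
|W_x|\le|Y^0(\overline{V'})|\,|\Hom_G(V',(TV')^*)|.
\end{equation}
Each component of a contributing $\bar x$ is a nonzero class, unramified at the base and good at all other positions. So (G2) bounds the number of $\bar x$. Each has at most $|\cC_\Sigma(V')|\prod_{i\ne i_0}|X_i(TV')|$ lifts $\xi$. This gives (1).

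For (2), the good cocycles with values in $\F_\ell(1)$ and in $\F_\ell(0)$ are exact annihilators at each position. Indeed, if $q_i\equiv1\bmod\ell$ both are spanned by $\kappa_a$; otherwise all of the former and only zero among the latter are good. By self-adjointness, a functional which kills the image of $\{\xi_\Sigma=0\}$ is made up of classes in $\mathcal H_0$ that are good at all positions other than the base. These vanish by (G2), since $n_{-1}-n_0\le-L/3$. The bound then follows from \eqref{eq:euler} and \eqref{eq:W}.
\end{proof}

\section{The first layer}
Let $F=K_{1,0}$. Let $C_a$ be the quotient of $A_{1,0}$ by the $\ell$-parts of the classes of the totally ramified primes. For a finite abelian $\ell$-group $A$, put
\[N_A=\Z_\ell[H/H^\ell]\otimes A,\qquad V_A=TN_A=\ker(N_A\to A).\]
Then $H^1(\Q,N_A)=H^1(F,A)$, and $N_A\to A$ induces corestriction. The group $\Gamma$ acts trivially on $N_A$, and $1+\tau+\dots+\tau^{\ell-1}$ kills $V_A$, so \eqref{eq:hyp} holds. Each $\Delta$-eigenspace of $V_A$ is isomorphic to $A$, and $V_A^{(1)}$ generates $V_A$ freely over $\Z_\ell[\zeta_\ell]$. The top of $V_A$ is $(A/\ell)(1)$ and its socle is $A[\ell]$. We take $e$ large in terms of the exponent of $A$ only.

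For $v\in\Sigma$, let $\cC_v$ consist of the cocycles in $Z_v(V_A)$ whose class in $H^1(F\otimes\Q_v,A)$ is trivial if $v$ is totally ramified in $F$, and unramified otherwise.

\begin{lem}\label{lem:class}
We have $|\cS|=|\Hom(C_a,A)|$ and $|\cC_\Sigma|/|Y_\Sigma(V_A)|=|A|^{-r_2}$.
\end{lem}

\begin{proof}
The group $\Hom(C_a,A)$ consists of the unramified classes in $H^1(F,A)$ which are trivial at the totally ramified primes. Triviality at the base follows from triviality at the others, because $(a^{1/\ell})$ is principal. A class unramified at the base has a unique representative in $Z(N_A)$ with $z(\tau_{i_0})=0$. If the class is unramified everywhere, its corestriction is an unramified character of $\Q$, so $z$ takes values in $V_A$. This proves the first equality.

We have $|N_A^{\Delta_v}|=|A|^{g_v+1}$. If $v$ is totally ramified, then $\cC_v=\partial(N_A^{\Delta_v})$ has order $|A|^{g_v}$. Otherwise, the cocycles in $Z_v(N_A)$ with unramified class number $|N_A^{\Delta_v}|$. Corestriction maps them onto the unramified characters of $D_v$, since some ramification index is prime to $\ell$. The kernel $\cC_v$ again has order $|A|^{g_v}$. Now use Lemma~\ref{lem:coord}(3).
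\end{proof}

\begin{prop}\label{prop:moment}
For generic $a$, we have $\cM(V_A)=|A|^{-r_2}+o(1)$.
\end{prop}

\begin{proof}
Write $V=V_A$ and $\overline A=A/\ell$. The map $V^*\to(TV)^*$ is bijective on $\omega$-eigenspaces. So every $G$-homomorphism $V\to(TV)^*$ lifts uniquely to some $\beta:V\to V^*$. Such a $\beta$ is killed by $\ell$, because $\gamma$ acts as $1$ on $V$ and as $1+\ell$ on $V^*$.

If $\beta$ comes from $W_x$, the symmetric part of the associated pairing factors through $\overline V\times\overline V\to\mu_\ell$. It is zero, since $\omega^2\ne\omega$. Thus $W_x$ is the direct sum of $X^0(\overline V{}^*)$ and the group of $\beta x$ with $\beta$ alternating. For such $\beta$, self-adjointness gives $\pair{Mx,\beta x}=0$. Put $\mathcal X=\{\xi\in\cC^0:M\bar x=\bar y\}$. Then
\begin{equation}\label{eq:gauss}
\cM(V)=\frac{|Y^0(\overline V)|}{|Y^0(V)|}\sum_{\beta\text{ alternating}}\ \sum_{\substack{\xi\in\mathcal X\\ x\text{ generates }V}}\psi(-\pair{y,\beta x}).
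\end{equation}

Let $\cK$ be the space of classes in $\mathcal H_1$ which are trivial at $\Sigma$, unramified at the base and good at the other positions. By Proposition~\ref{prop:main}(2), $\dim\cK=n_0-n_1+O(1)$. The subgroup $\xi_\Sigma=0$ of $\mathcal X$ maps onto $\cK\otimes\overline A$. So $x$ generates $V$ for all but $o(|\mathcal X|)$ elements of $\mathcal X$, and we may drop that condition. By Proposition~\ref{prop:main}(2), \eqref{eq:euler} and Lemma~\ref{lem:class}, the term $\beta=0$ contributes $|A|^{-r_2}$.

It remains to show that the terms $\beta\ne0$ are $o(1)$. By Lemma~\ref{lem:coord}(1), $2\pair{y,\beta x}$ is the sum of the local invariants of $\xi\cup\beta\xi$. Let $\overline G=\Gal(K_{1,1}/\Q)=\F_\ell\rtimes\Delta$, and let $\delta:A\to H^1(\overline G,V)$ be the connecting map. The class of $\xi_i$ is the restriction of $\delta$ of a lift of $\bar x_i\in\overline A$. The group $H^2(\overline G,\mu_\ell)$ has order $\ell$. So $\delta(\cdot)\cup\beta\delta(\cdot)$ is a symmetric bilinear form $s_\beta$ on $\overline A$.

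We claim that $s_\beta\ne0$. Put $V_1=V_{\F_\ell}$ and $N_1=N_{\F_\ell}$. Some matrix entry of $\beta$ is a nonzero map $V_1\to V_1^*$. Both modules are uniserial, with the same $\ell-1$ distinct composition factors in the same order, so this map is an isomorphism. Cup product with $\delta(1)$ is, up to sign, the connecting map $H^1(\overline G,V_1^*)\to H^2(\overline G,\mu_\ell)$. It is injective because $N_1^*$ is cohomologically trivial. As $\delta(1)\ne0$, the claim follows.

The group $H^2(\overline G,\mu_\ell)$ is generated by the extension $\Z/\ell^2\rtimes\Delta$. Let $c_i\in\F_\ell$ be the invariant of this generator at $q_i$. The map $D_{q_i}\to\overline G$ lifts to $\Z/\ell^2\rtimes\Delta$ if and only if $q_i\equiv\omega(q_i)\bmod\ell^2$. So $c_i\ne0$ exactly when $q_i^{\ell-1}\not\equiv1\bmod\ell^2$, which happens at $(1-1/\ell)L+o(L)$ positions. By (G3), $\cK$ injects into the coordinates at these positions. Hence the form $\sum_ic_ix_i^2$ has rank on $\cK$ at least
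\[2\dim\cK-\Bigl(1-\frac1\ell\Bigr)L+o(L)=\Bigl(1+\frac1\ell-\frac2{\ell-1}\Bigr)L+o(L)\ge\frac L3+o(L).\]
On each coset of $\{\xi_\Sigma=0\}$ in $\mathcal X$, the phase in \eqref{eq:gauss} is a quadratic polynomial on $\cK\otimes\overline A$. Its quadratic part is a nonzero multiple of $\sum_ic_is_\beta(\bar x_i,\bar x_i)$, whose rank tends to infinity. So the sum over $\mathcal X$ is $o(|\mathcal X|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
We first find the law of $C_a$. Let $V'\subset V_A$. Its socle has trivial action and has the same length as its top. If some $j_s\ne1$, then $\vartheta(V')\le-L/3$, and $\cM(V')=o(1)$ by Proposition~\ref{prop:main}(1). Otherwise $V'$ is generated by $V'^{(1)}$, so $V'=V_{A'}$ for a subgroup $A'\subset A$. The local conditions for $A$ restrict to those for $A'$. Thus Theorem~\ref{thm:mean}, Lemma~\ref{lem:class} and Proposition~\ref{prop:moment} give
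\[\E\,\mathbf 1_{\mathrm{generic}}|\Hom(C_a,A)|=\sum_{A'\subset A}|A'|^{-r_2}+o(1).\]
So on generic $a$ the mean number of surjections $C_a\to A$ tends to $|A|^{-r_2}$. The generic set is the same for all $A$ of a given exponent, and it has proportion $1-o(1)$. These are the moments of the distribution in (2), and they determine the limiting law of $C_a/\ell^k$ for every $k$ \cite[Theorem 3.1 and Lemma 3.2]{Woo}. Hence $C_a$ has that distribution.

Next we prove (1). Apply \S4 to $N=V_1$, with $\cC_v=Z_v(TV_1)$ for $v\in\Sigma$. Every nonzero submodule of $TV_1$ has trivial action on its socle, and its top is not $\F_\ell(1)$. So $\E\,\mathbf 1_{\mathrm{generic}}|\cS|=1+o(1)$, and $\cS=0$ for almost all $a$. Take a generic $a$ with $\cS=0$.

Let $\mathcal V$ be the group of $\alpha\in F^\times/F^{\times\ell}$ whose divisor is divisible by $\ell$. Its dimension is $\rank_\ell A_{1,0}+r_2$. View $\alpha\in\mathcal V$ in $H^1(\Q,N_1^*)$, and let $z$ be its image in the cohomology of $N_1^*/\mu_\ell=V_1^*\cong V_1$. At a position $i$, the units of the completion of $F$ come from $\Q_{q_i}$ modulo $\ell$-th powers. So $z$ is locally trivial at every position.

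By (G1) the image of $z$ in the top $\F_\ell(1)$ is zero. So $z$ takes values in $TV_1$, and after subtracting a coboundary it lies in $\cS=0$. Hence $\alpha$ comes from $\Q^\times$. A rational number lies in $\mathcal V$ exactly when its valuations are divisible by $\ell$ at the primes which are not totally ramified. The kernel of $\Q^\times/\Q^{\times\ell}\to F^\times/F^{\times\ell}$ is generated by $a$. Therefore $\dim\mathcal V=t(a)-1$, and the totally ramified primes generate $A_{1,0}[\ell]$. This proves (1).

Finally, (1) gives $C_a=A_{1,0}/A_{1,0}[\ell]\cong\ell A_{1,0}$ for almost all $a$, which proves (2).
\end{proof}

\section{Stability of $\ell$-class groups}
Fix $\epsilon>0$. Choose $\Sigma$, a finite set of values of $a_\Sigma$, and an integer $s$, such that all $a$ outside a set of upper density $\epsilon$ have the following properties. They belong to one of our families, $a\notin\Q_\ell^{\times\ell^{s+1}}$, and $\ell^{s+1}\nmid v_p(a)$ for every $p\mid a$. We consider only these $a$, and take $e>s$. For $v\mid a\ell$, the image of $D_v$ in $G$ contains $H^{\ell^s}$. There are at most $\ell^s$ primes above $\ell$ in $K_{\infty,\infty}$. In this section the constants $C$ depend only on $\ell,\Sigma,s,\epsilon$. In particular they do not depend on $n$ or $e$.

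Let $\cY$ be the Galois group of the maximal abelian extension of $K_{\infty,\infty}$ of exponent $\ell$ which is unramified everywhere and split above $\ell$. Put
\[G_n=H^{\ell^n}\rtimes\Gamma=\Gal(K_{\infty,\infty}/K_{n,1}),\qquad d(n)=\dim_{\F_\ell}\cY_{G_n}.\]
The sequence $d(n)$ is nondecreasing.

\begin{lem}\label{lem:stable}
If $d(n)=d(n+1)$, then $\cY_\Gamma$ has finite dimension $d(n)$.
\end{lem}

\begin{proof}
Put $T_n=\tau^{\ell^n}-1$. The hypothesis says that $T_n\cY\subset(\gamma-1)\cY+T_n^\ell\cY$. In $\F_\ell[[G_n]]$ we have $\gamma T_n\gamma^{-1}\equiv T_n\bmod T_n^\ell$. So $T_n^{i-1}$ commutes with $\gamma$ modulo $T_n^{i+\ell-2}$. Since $\ell\ge3$, multiplying by $T_n^{i-1}$ gives
\[T_n^i\cY\subset(\gamma-1)\cY+T_n^{i+1}\cY\qquad(i\ge1).\]
By compactness $T_n\cY\subset(\gamma-1)\cY$.
\end{proof}

Let $P_n=\F_\ell[H/H^{\ell^n}]=\F_\ell[[T]]/T^{\ell^n}$. Let $\Sel(P_n(j))$ be the group of classes in $H^1(\Q,P_n(j))$ which are trivial at $\ell$ and unramified outside $a\ell$. By Shapiro's lemma, $\bigoplus_j\Sel(P_n(j))$ is the corresponding subgroup of $H^1(K_{n,1},\F_\ell)$. At a prime $q\mid a$, $q\ne\ell$, the field $K_{\infty,\infty}$ has no local $\ell$-extension. So this subgroup restricts into $\Hom(\cY,\F_\ell)^{G_n}$. The kernel and cokernel are controlled by $H^1$ and $H^2$ of $G_n$ and by $H^1$ of its decomposition groups above $\ell$. Each of these has dimension at most $2$. Hence
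\begin{equation}\label{eq:control}
\Bigl|d(n)-\sum_j\dim\Sel(P_n(j))\Bigr|\le C.
\end{equation}

\begin{prop}\label{prop:uniform}
For all $j$ we have $\dim\Sel(P_1(j))\ge r-C$. For each fixed $n$ and $e$ large,
\[\E\,\mathbf 1_{\mathrm{generic}}|\Sel(P_n(j))|\le(C+o(1))\,\ell^r.\]
\end{prop}

\begin{proof}
The module $P_1(j)$ has a submodule $V'$ with top $\F_\ell(1)$. At every position,
\[|H^1(\Q_{q_i},V')|/|H^0(\Q_{q_i},V')|=|H^2(\Q_{q_i},V')|\ge\ell.\]
By the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}, the classes with values in $V'$ which are trivial at $\Sigma$ and unramified outside $S$ span at least $r-C$ dimensions. They map to $\Sel(P_1(j))$ with bounded kernel. This proves the lower bound.

For the upper bound, let $\tau$ act on $\F_\ell((T))$ as multiplication by $1+T$, and let $c\in\Z_\ell^\times$ act by $T\mapsto(1+T)^c-1$. Take
\[N=\bigl(T^{-1}\F_\ell[[T]]/T^{\ell^n}\F_\ell[[T]]\bigr)(j),\qquad V=P_n(j).\]
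Since $\gamma-1$ raises the $T$-adic order by at least $\ell-1$, \eqref{eq:hyp} holds. Let $\cC_\ell$ be the coboundaries. For the other $v\in\Sigma$, let $\cC_v$ be all cocycles if $v\mid a$, and the unramified ones otherwise.

Let $\F_\ell(j')$ be the socle of $V$. The index of $\cC_i$ in $Z_i(V)$ is $|Y_i(\F_\ell(j'))|$. The condition at the base has index at most $|V^{(1)}|\le\ell|V^\Delta|$, and each class has at least $|V^\Delta|/\ell$ representatives. Hence
\begin{equation}\label{eq:sel}
|\Sel(V)|\le\ell^{\,n_{j'}+2}|\cS|.
\end{equation}

Let $V'\subset V$ have length $k\ge1$. If its top is not $\F_\ell(1)$, then $\cM(V')=o(\ell^{n_0-n_{j'}})$ by Proposition~\ref{prop:main}(1). Suppose the top is $\F_\ell(1)$, so that $\vartheta(V')=n_0-n_{j'}$. Each $\Delta$-eigenspace of $V'$ has dimension within $1$ of $k/(\ell-1)$. The $H^{\ell^s}$-invariants of any subquotient of $V$ have dimension at most $\ell^s$. It follows that $|\cC_v(V')|\le C|V'^{\Delta_v}|$ for all $v\in\Sigma$. By Lemma~\ref{lem:coord}(3),
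\[|\cC_\Sigma(V')|/|Y_\Sigma(V')|\le C\ell^{-k/2}.\]

We now bound $\Hom_G(V',(TV')^*)$. Both modules are uniserial, so its dimension is at most the number of lengths which occur for the image of a nonzero homomorphism. Let $Q$ be a subquotient of either module, of length at least $\ell$, with generator $\eta$. Define $c(Q)\in\F_\ell$ by
\[(\gamma-1)\eta\equiv c(Q)T^{\ell-1}\eta\pmod{T^\ell Q}.\]
This is independent of $\eta$, and $c(TQ)=c(Q)+1$ when both sides are defined. An image of length at least $\ell$ has the same invariant $c$ and the same top as $V'$. This determines its length modulo $\ell(\ell-1)$. So the dimension is at most $k/6+C$.

Proposition~\ref{prop:main}(2) now gives $\cM(V')\le C\ell^{-k/3}\ell^{\,n_0-n_{j'}}$. Sum over $k$, add $\cM(0)=1$, and apply Theorem~\ref{thm:mean} and \eqref{eq:sel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
By \eqref{eq:control}, Proposition~\ref{prop:uniform} and Markov's inequality, there is an integer $C$ with the following property. For each fixed $n\ge1$, outside a further set of upper density $\epsilon$,
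\[(\ell-1)r-C\le d(1)\le d(n)\le(\ell-1)r+C.\]
Take $n=2C+2$. Two consecutive values of $d$ must then agree. By Lemma~\ref{lem:stable},
\[\dim\cY_\Gamma\le(\ell-1)r+C.\]
Only finitely many primes lie above $\ell$, so Nakayama's lemma gives (1) for these $a$.

For $m\ge1$, restrict unramified characters of $K_{n,m}$ to $K_{\infty,\infty}$. This gives
\[\rank_\ell A_{n,m}\le\dim\cY_{\Gamma^{\ell^{m-1}}}+\ell^s+2\le\ell^{m-1}\dim\cY_\Gamma+\ell^s+2.\]
Also $A_{n,0}$ is a summand of $A_{n,1}$. As $\epsilon$ is arbitrary, this proves (1) and all the assertions on ranks.

It remains to deduce the formula for $h_{n,m}$. First let $m\ge2$. For large $n$, the extension $K_{n+2,m}/K_{n,m}$ is cyclic of degree $\ell^2$ and ramified, and every ramified prime is totally ramified. At $\ell$ this holds because the inertia group contains the commutators of the decomposition group, hence $H^{\ell^{s+1}}$. So the norm maps are eventually surjective, and $\mathcal A=\varprojlim_nA_{n,m}$ is a finitely generated $\Z_\ell$-module. The kernels $\mathcal A_n$ of $\mathcal A\to A_{n,m}$ decrease to zero. Thus $\mathcal A_n\subset\ell^2\mathcal A$ for large $n$.

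Let $\sigma$ generate $\Gal(K_{n+2,m}/K_{n,m})$ and put $Q=\mathcal A_n/\mathcal A_{n+2}$. By the Claim in the proof of \cite[Proposition 3.2]{LOXZ},
\[(\sigma-1)A_{n+2,m}\subset Q,\qquad \mathcal A_{n+1}/\mathcal A_{n+2}=(1+\sigma+\dots+\sigma^{\ell-1})Q.\]
Since $Q\subset\ell^2A_{n+2,m}$, the first relation gives $(\sigma-1)Q\subset\ell^2Q$. The second then gives $\mathcal A_{n+1}=\ell\mathcal A_n+\mathcal A_{n+2}$. Iterating, we get $\mathcal A_{n+1}=\ell\mathcal A_n$ for all large $n$. Hence $v_\ell(h_{n,m})=\lambda_mn+\nu_m$ for large $n$, with $\lambda_m=\rank_{\Z_\ell}\mathcal A$.

Finally let $m\le1$, and let $\mathcal A$ be the limit just constructed for $m=2$. The cyclic group $\mathfrak g=\Gal(K_{n,2}/K_{n,m})$ acts compatibly for all $n$. At most $\ell^s$ finite primes ramify in $K_{n,2}/K_{n,m}$. By Chevalley's ambiguous class number formula, the orders of $A_{n,m}$ and $(A_{n,2})_{\mathfrak g}$ have bounded ratio. For a fixed large $n_*$, the latter group is the quotient of $\mathcal A_{\mathfrak g}$ by the image of $\ell^{n-n_*}\mathcal A_{n_*}$. So $v_\ell(h_{n,m})=\lambda_mn+O(1)$, with $\lambda_m=\rank_{\Z_\ell}\mathcal A_{\mathfrak g}$.
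\end{proof}

\begin{thebibliography}{LOXZ}
\bibitem[CE]{CE} F. Calegari and M. Emerton, \emph{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. 160 (2005), 97--144.
\bibitem[FK]{FK} \'E. Fouvry and J. Kl\"uners, \emph{On the 4-rank of class groups of quadratic number fields}, Invent. Math. 167 (2007), 455--513.
\bibitem[Fuk]{Fuk} T. Fukuda, \emph{Remarks on $\Z_p$-extensions of number fields}, Proc. Japan Acad. Ser. A 70 (1994), 264--266.
\bibitem[Ger86]{Ger86} F. Gerth III, \emph{Densities for 3-class ranks of pure cubic fields}, Acta Arith. 46 (1986), 227--242.
\bibitem[Ger87]{Ger87} F. Gerth III, \emph{Densities for ranks of certain parts of $p$-class groups}, Proc. Amer. Math. Soc. 99 (1987), 1--8.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem, II}, Invent. Math. 118 (1994), 331--370.
\bibitem[KP]{KP} P. Koymans and C. Pagano, \emph{On the distribution of $\mathrm{Cl}(K)[l^\infty]$ for degree $l$ cyclic fields}, J. Eur. Math. Soc. 24 (2022), 1189--1283.
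\bibitem[KS]{KS} P. Koymans and A. Smith, \emph{Sums of rational cubes and the 3-Selmer group}, arXiv:2405.09311.
\bibitem[Lei]{Lei} A. Lei, \emph{Estimating class numbers over metabelian extensions}, Acta Arith. 180 (2017), 347--364.
\bibitem[LOXZ]{LOXZ} J. Li, Y. Ouyang, Y. Xu and S. Zhang, \emph{$\ell$-Class groups of fields in Kummer towers}, arXiv preprint, 2019.
\bibitem[Mor]{Mor} M. Morishita, \emph{Knots and Primes}, Springer, 2012.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.
\bibitem[RZ]{RZ} P. Roquette and H. Zassenhaus, \emph{A class rank estimate for algebraic number fields}, J. London Math. Soc. 44 (1969), 31--38.
\bibitem[SS]{SS} K. Schaefer and E. Stubley, \emph{Class groups of Kummer extensions via cup products in Galois cohomology}, arXiv:1806.00517.
\bibitem[Smi]{Smi} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, J. Amer. Math. Soc. 39 (2026).
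\bibitem[Sta]{Sta} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974), 135--152.
\bibitem[TZ]{TZ} J. Thorner and A. Zaman, \emph{A unified and improved Chebotarev density theorem}, Algebra Number Theory 13 (2019), 1039--1068.
\bibitem[Woo]{Woo} M. M. Wood, \emph{Random integral matrices and the Cohen--Lenstra heuristics}, Amer. J. Math. 141 (2019), 383--398.
\end{thebibliography}

\end{document}
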